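\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\LL{\mathcal{L}}
\newcommand\NN{\mathcal{N}}
\newcommand\FF{\mathcal{F}}
\newcommand\one{\mathbf{1}}
\DeclareMathOperator{\Aut}{Aut}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title[A local limit theorem for critical percolation]{A local limit theorem and smoothness at the threshold for percolation on non-amenable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Bernoulli bond percolation on a non-amenable transitive graph satisfying the spectral condition $p_c<p_{2\to2}$. According to a recent preprint, every non-amenable transitive graph satisfies it. We prove that the critical cluster $K$ of a vertex obeys the local limit theorem $\PP_{p_c}(|K|=n)\sim Cn^{-3/2}$, with an expansion to all orders, and that the percolation probability is $C^\infty$ on $[p_c,1)$, the critical point included. The proof adapts the strategy by which M.~Dussaule turned rough estimates of the Green function of a relatively hyperbolic group into precise asymptotics. It sharpens the two-sided bounds of Aizenman--Newman, Barsky--Aizenman and Hutchcroft.
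\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be an infinite, connected, locally finite, vertex-transitive graph, for instance a Cayley graph, and fix a vertex $o$. Under $\PP_p$, the edges of $G$ are independently open with probability $p$. Let $K$ be the set of vertices joined to $o$ by an open path. The percolation probability and the (truncated) susceptibility are
$$\theta(p)=\PP_p(|K|=\infty),\qquad \chi(p)=\E_p\big[|K|\one_{|K|<\infty}\big],$$
and the critical parameter is $p_c=\inf\{p:\theta(p)>0\}$. A basic problem is to find the asymptotics of $\PP_{p_c}(|K|=n)$ and the nature of the singularities of $\theta$ and $\chi$ at $p_c$.

On a regular tree, $K$ is a branching process and everything can be computed. One finds that $\PP_{p_c}(|K|=n)\sim Cn^{-3/2}$, that $\chi$ has a simple pole and that $\theta$ is smooth up to $p_c$. On $\Z^d$ with $d$ large enough, the local limit theorem with exponent $3/2$ was proved by T.~Hara and G.~Slade \cite{HS} with the lace expansion, which requires a small parameter.

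On non-amenable graphs there is no small parameter in general, and the theory rests on a spectral condition. Let $T_p(x,y)$ be the probability that $x$ and $y$ are joined by an open path, and let $p_{2\to2}$ be the supremum of the $p$ for which the matrix $T_p$ is bounded on $\ell^2(V)$. The condition is
\begin{equation}\label{gap}
p_c<p_{2\to2}.
\end{equation}
It was introduced by T.~Hutchcroft, who proved it for non-amenable hyperbolic graphs \cite{H1} and for non-unimodular graphs \cite{H2,H3}. A preprint of OpenAI \cite{OAI} establishes it for all non-amenable quasi-transitive graphs.

Condition~\eqref{gap} implies the triangle condition. By the work of M.~Aizenman, D.~Barsky and C.~Newman \cite{AN,BA}, it thus determines the orders of magnitude of $\theta$, of the subcritical susceptibility and of the tail $\PP_{p_c}(|K|\geq n)$. Hutchcroft \cite{H4} added two-sided bounds for finite supercritical clusters, and J.~Hermon and Hutchcroft \cite{HH} proved that $\theta$ is analytic on $(p_c,1)$. These results show that $\theta'$ is bounded near $p_c$. They leave open whether the higher derivatives are bounded, and they do not give the order of the individual probabilities $\PP_{p_c}(|K|=n)$. We settle both questions.

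\begin{theorem}\label{LLT}
Let $G$ be a non-amenable transitive graph satisfying~\eqref{gap}. There exist $c_0>0$ and real numbers $c_1,c_2,\dots$ such that for every $k\geq1$,
$$\PP_{p_c}(|K|=n)=n^{-3/2}\Big(c_0+\frac{c_1}{n}+\dots+\frac{c_{k-1}}{n^{k-1}}+O(n^{-k})\Big).$$
\end{theorem}

\begin{theorem}\label{smooth}
Under the same assumptions, $\theta$ is $C^\infty$ on $[p_c,1)$. For some $\delta>0$, the function $|p-p_c|\chi(p)$ extends to a $C^\infty$ function on $[p_c-\delta,p_c]$ and to a $C^\infty$ function on $[p_c,p_c+\delta]$. The two extensions take the same value $\chi_0>0$ at $p_c$, and
$$\chi_0\,\theta'(p_c+)=4\pi c_0^2.$$
\end{theorem}

The proof also produces the incipient infinite cluster, in the sense introduced by H.~Kesten in the plane \cite{Kes}.

\begin{corollary}\label{IIC}
Under the same assumptions, fix $n$ and consider the ball of radius $n$ about $o$ in the open cluster of $o$, for the graph distance of the cluster. Its law under $\PP_p(\,\cdot\mid |K|=\infty)$ converges as $p$ decreases to $p_c$.
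\end{corollary}

By \cite{H1}, these results apply to every Cayley graph of a non-elementary hyperbolic group. By \cite{OAI}, which is not used anywhere else below, they apply to every non-amenable transitive graph. We do not claim that the expansions converge, so analyticity of $\theta$ at $p_c$ is not decided here.

\medskip
The plan of the proof comes from M.~Dussaule's local limit theorem for random walks on relatively hyperbolic groups \cite{Dus}, which builds on work of S.~Gou\"ezel and S.~Lalley \cite{GL,Gou}. Under a spectral non-degeneracy assumption, Dussaule starts from the rough estimate $\mathsf G''\asymp(\mathsf G')^3$ for the Green function $\mathsf G(r)$. He expresses both sides with a transfer operator on an infinite alphabet, isolates its leading eigenvalue, and deals with the lack of compactness by truncating the length of words and the size of letters. The outcome is that $\mathsf G''/(\mathsf G')^3$ converges. In other words, $r$ is a regular function of $\mathsf G$, although $\mathsf G$ is a singular function of $r$.

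For us, \eqref{gap} is the non-degeneracy assumption, the mean-field bounds are the rough estimates, and the Green function is replaced with the magnetization $M=1-\E_p[(1-h)^{|K|}]$. We show in Theorem~\ref{state} that $h$ has an expansion to all orders in powers of $p-p_c$ and $M$. We call this expansion the equation of state.

The graph carries no automaton and no hyperbolic geometry, so the theorems of \cite{Dus} do not apply, and the coding must come from the cluster itself. Condition~\eqref{gap} makes long open cycles exponentially rare. If we cut the cluster into pieces of depth $L$, these pieces therefore reproduce like a multitype branching process, up to an error $e^{-cL}$. This gives a finite polynomial system, reminiscent of the exact one found by Lalley for random walks on free groups \cite{Lal}. The number of types is enormous. The main point is that the leading eigenvalue of the associated transfer operator can nevertheless be isolated at a cost which is only polynomial in $L$. Since the error is exponentially small, we can then let $L$ tend to infinity in every Taylor coefficient.

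\subsection{Organization of the paper}
Section~\ref{Sbackground} collects the known estimates and a few consequences of them. In Section~\ref{Stransfer}, we construct the transfer operator and prove a minorization for it by gluing clusters. In Section~\ref{Sstate}, we derive the equation of state, Theorem~\ref{smooth} and Corollary~\ref{IIC}. In Section~\ref{SLLT}, we obtain Theorem~\ref{LLT} by Fourier inversion and identify $c_0$.

\section{Background}\label{Sbackground}

From now on, $G$ is non-amenable, transitive, of degree $d$, and satisfies~\eqref{gap}. The letters $c,C$ denote positive constants which depend only on $G$ and may change from line to line. We write $f\asymp g$ if $cg\leq f\leq Cg$, and we always set $t=p-p_c$.

\subsection{Rough estimates}
We rely on the following result.

\begin{theorem}\label{rough}
There exists $\delta>0$ such that the following holds for $|t|<\delta$ and $n\geq1$.
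\begin{enumerate}
\item[(a)] $\chi(p)\asymp|t|^{-1}$ if $t<0$, $\theta(p)\asymp t$ if $t>0$, and $\PP_{p_c}(|K|\geq n)\asymp n^{-1/2}$.
\item[(b)] $\PP_p(n\leq|K|<\infty)\leq Cn^{-1/2}e^{-ct^2n}$.
\end{enumerate}
\end{theorem}

Part~(a) is the consequence of the triangle condition found in \cite{AN,BA}; see \cite{H2,H3} for general transitive graphs. Part~(b) is the upper bound in the main theorem of \cite{H4}. We decrease $\delta$ so that $0<p_c-\delta$ and $p_c+\delta<p_{2\to2}$, and we set $T=T_{p_c+\delta}$. This bounded operator dominates $T_p$ entrywise for $|t|<\delta$.

\subsection{Exploring a cluster}
A \emph{state} is a pair $\xi=(A,S)$ of disjoint finite sets of vertices. Let $K_\xi$ be the set of vertices joined to $S$ by an open path avoiding $A$, and let $\mathbf K_\xi$ be the graph formed by $K_\xi$ and the open edges between its vertices. The \emph{level} of a vertex is its distance from $S$ in $\mathbf K_\xi$. We denote by $S_n(\xi)$ the set of vertices of level $n$, and by $B_n(\xi)$ the set of vertices of level at most $n$. We identify a vertex $x$ with the state $(\emptyset,\{x\})$.

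Fix an enumeration of $V$. The \emph{parent} of a vertex of level $n\geq1$ is its first neighbor in $\mathbf K_\xi$ of level $n-1$. This organizes $K_\xi$ into a forest whose roots are the elements of $S$.

Let $\FF_n$ be the $\sigma$-algebra generated by $B_{n-1}(\xi)$ and by the status of the edges of $G\setminus A$ touching this set. It determines the forest up to level $n$. Given $\FF_n$, the set $K_\xi\setminus B_{n-1}(\xi)$ is distributed as the cluster of the state $(A\cup B_{n-1}(\xi),S_n(\xi))$. In particular, it is dominated by the union of the clusters of the vertices of $S_n(\xi)$ in an independent percolation on $G$. We call this the Markov property.

Say that $(p,h)$ is \emph{admissible} if $|t|<\delta$ and $h$ is a complex number such that $z=1-h$ satisfies $|z|\leq1$. We agree that $z^\infty=0$, even for $z=1$, and set
$$F_{p,h}(\xi)=\E_p\big[1-z^{|K_\xi|}\big],\qquad M(p,h)=F_{p,h}(o),\qquad \varepsilon=|t|+|h|^{1/2}.$$
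The function $F_{p,h}$ is invariant under $\Aut(G)$, and $M(p,0)=\theta(p)$.

The function equal to $\min(2,|h|k)$ for finite $k$ and to $2$ for $k=\infty$ is non-decreasing, subadditive and dominates $|1-z^k|$. Since $|K_\xi|\leq\sum_{u\in S}|K_u|$, Theorem~\ref{rough} gives
\begin{equation}\label{apriori}
|F_{p,h}(\xi)|\leq C|S|\varepsilon,\qquad\text{and}\qquad M(p_c,h)\asymp\sqrt h\quad\text{for }0<h<1.
\end{equation}

\subsection{Long paths and large balls}
The next two lemmas are variants of known estimates; see \cite{H3} for the first and \cite{AN,Sap} for the second. We use the BK inequality: the probability that several increasing events occur on disjoint finite sets of edges is at most the product of their probabilities.

Let $T^{(L)}(x,y)$ be the $\PP_{p_c+\delta}$-probability that $x$ and $y$ are joined by an open self-avoiding path of length at least $L$.

\begin{lemma}\label{long}
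The norm of $T^{(L)}$ on $\ell^2(V)$ is at most $Ce^{-cL}$.
\end{lemma}

\begin{proof}
On such a path, there are at least $\binom Lk$ ways of choosing $k$ vertices, and each choice cuts the path into $k+1$ edge-disjoint connections. By the BK inequality, $\binom LkT^{(L)}\leq T^{k+1}$ entrywise. Thus $\|T^{(L)}\|\leq\|T\|^{k+1}(k/L)^k$, and we take $k=\lfloor L/(2\|T\|)\rfloor$.
\end{proof}

\begin{lemma}\label{balls}
If $n\geq1$ and $t\leq1/n$, then
$$\E_p|B_n(o)|\leq Cn\qquad\text{and}\qquad\PP_p(|B_n(o)|>m)\leq2e^{-cm/n^2}\quad\text{for all }m>0.$$
\end{lemma}

\begin{proof}
Let $\beta=\E_p|B_n(o)|$ and $q=p_cn/(n+1)$. By monotonicity, we may assume that $p\geq q$. Keeping each open edge with probability $q/p$, we see that $(q/p)^n\beta\leq\chi(q)\leq Cn$. Since $(p/q)^n\leq C$, we get $\beta\leq Cn$.

If $x_1,\dots,x_k\in B_n(o)$, their ancestral lines form a tree. This tree is the image of one of the $(2k-3)!!$ trivalent trees with leaves labelled $o,x_1,\dots,x_k$, whose $2k-1$ edges are sent to edge-disjoint open paths of length between $0$ and $n$. The BK inequality gives
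$$\E_p|B_n(o)|^k\leq(2k-3)!!\,\beta^{2k-1}\leq k!\,(2\beta^2)^k.$$
Hence $\E_p\exp(|B_n(o)|/(4\beta^2))\leq2$, and Markov's inequality concludes.
\end{proof}

\subsection{Haar weights}
Let $\lambda$ be the left Haar measure on $\Aut(G)$ giving mass $1$ to the stabilizer of $o$. Let $w(x)$ be the mass of the stabilizer of $x$, and put $w(W)=\sum_{x\in W}w(x)$. By left invariance,
\begin{equation}\label{haar}
\lambda\{\gamma:\gamma x=y\}=w(x)\qquad\text{for all }x,y\in V.
\end{equation}
The ratios $w(y)/w(x)$ are invariant under automorphisms, see \cite[Section~8.2]{LP}. If $k(x,y)\geq0$ is symmetric and invariant, integrating the identity $k(x,\gamma^{-1}x)=k(\gamma x,x)$ gives the mass transport formula
\begin{equation}\label{transport}
\sum_yk(x,y)w(y)=w(x)\sum_yk(x,y).
\end{equation}
On a Cayley graph, $w$ is identically $1$ and $w(W)$ is just the cardinality of $W$.

\section{The transfer operator}\label{Stransfer}

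In this section, $L$ is an integer, always assumed large enough, and
$$D=L^3,\qquad N=D^8,\qquad Q=D^{20}.$$
Constants do not depend on $L$, so bounds of the form $L^Ce^{-cL}$ are simply written $e^{-cL}$. A quantity is \emph{negligible} if it is $O(L^{-k})$ for every $k$.

\subsection{Coding the cluster}
Consider the states $(A,S)$ such that $S\neq\emptyset$ and $A\cup S$ is connected, with at most $D$ vertices. They form finitely many orbits under $\Aut(G)$. Let $\Sigma$ be a set of representatives containing $o$. We endow $\C^\Sigma$ with the supremum norm. We extend each $f\in\C^\Sigma$ to these orbits by invariance, and to all other states by $0$. In Sections~\ref{Stransfer} and~\ref{Sstate}, we also regard $F_{p,h}$ as an element of $\C^\Sigma$, by restriction.

Let $\xi\in\Sigma$ and $x\in S_n(\xi)$. The \emph{family} $V_x$ consists of $x$ and its descendants of level at most $n+L$. It defines the state
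$$\eta_x=\big(V_x\setminus S_{n+L}(\xi),\;V_x\cap S_{n+L}(\xi)\big).$$
For $f\in\C^\Sigma$, we define $\Phi(t,h,f)\in\C^\Sigma$ by
$$\Phi(t,h,f)(\xi)=\frac1N\sum_{n=1}^N\E_p\Big[\one_{|B_{n+L}(\xi)|\leq Q}\Big(1-z^{|B_{n+L-1}(\xi)|}\prod_{x\in S_n(\xi)}\big(1-f(\eta_x)\big)\Big)\Big].$$

\begin{proposition}\label{fixed}
If $(p,h)$ is admissible and $|t|\leq1/Q$, then
$$\|F_{p,h}-\Phi(t,h,F_{p,h})\|\leq e^{-cL}.$$
\end{proposition}

\begin{proof}
Fix $\xi=(A,S)\in\Sigma$ and $1\leq n\leq N$, and drop $\xi$ from the notations $S_k$ and $B_k$. Since $B_k\subset\bigcup_{u\in S}B_k(u)$, Lemma~\ref{balls} gives
\begin{equation}\label{cap}
\E_p|B_n|\leq CDN,\qquad\PP_p(|B_{n+L}|>Q)\leq e^{-cL}.
\end{equation}
By the Markov property at level $n$, the probability that $|V_x|>D$ for some $x\in S_n$ is at most $\E_p|S_n|\,\PP_p(|B_L(o)|>D)\leq e^{-cL}$. Both truncations are thus harmless, and it suffices to prove that
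\begin{equation}\label{factor}
\E_p\Big|\E_p\big[z^{|K_\xi\setminus B_{n+L-1}|}\mid\FF_{n+L}\big]-\prod_{x\in S_n}Z(\eta_x)\Big|\leq e^{-cL},
\end{equation}
where $Z(\eta)=\E_p[z^{|K_\eta|}]$.

Condition on $\FF_{n+L}$. Take independent percolations $\omega^x$, $x\in S_n$, and let $K^x$ be the cluster of $\eta_x$ in $\omega^x$. Define a configuration $\omega'$ as follows. An edge touching some $K^x$ takes its value in $\omega^x$, for the first such $x$, and the other edges are sampled afresh. Resampling the edges that do not touch a cluster preserves the product measure. By backward induction on $x$, the law of $\omega'$ is therefore $\PP_p$.

Suppose that the sets $K^x$ avoid $A\cup B_{n+L-1}$ and are at mutual distance at least $2$ in $G$. Then the cluster of $(A\cup B_{n+L-1},S_{n+L})$ in $\omega'$ is their disjoint union. Let $J(u,v)$ be the indicator that $u,v$ are equal or adjacent, and let $U=TJT$, which dominates $T$. The conditional probability that our supposition fails is at most
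$$\sum_{x\in S_n}\ \sum_{y\in V_x\cap S_{n+L}}\ \sum_{y'\in(A\cup B_{n+L})\setminus V_x}U(y,y').$$

There are three kinds of pairs $(y,y')$ in this sum. First, $y'$ may lie in $A$. Second, the ancestral lines of $y$ and $y'$ may be disjoint. In both cases, the line of $y$ has length at least $L$. Third, the two lines may separate at a vertex $v$. The level of $v$ is then less than $n$, since $y'\notin V_x$, so the branch from $v$ to $y$ has length at least $L$. By the BK inequality, the expectation of the sum is at most
$$\sum_{u\in S,\,y'\in A}(T^{(L)}U)(u,y')+\sum_{u,u'\in S}(T^{(L)}UT)(u,u')+\sum_v\PP_p(v\in B_n)(T^{(L)}UT)(v,v).$$
Each matrix entry is at most $Ce^{-cL}$ by Lemma~\ref{long}. Together with~\eqref{cap} and $|z|\leq1$, this proves~\eqref{factor}.
\end{proof}

The event $|B_{n+L}(\xi)|\leq Q$ is a finite union of atoms of $\FF_{n+L}$. Each has probability $p^i(1-p)^j$ with $i+j\leq dQ$. Hence $\Phi$ is a polynomial map, which makes sense for complex $t$ and $h$. If $|t|\leq1/Q$, then $|p^i(1-p)^j|\leq Cp_c^i(1-p_c)^j$. It follows that $\|\Phi\|\leq C$ whenever $|t|,|h|,\|f\|\leq1/Q$. Since $\Phi(t,0,0)=0$, separating the linear part at the origin gives
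\begin{equation}\label{taylor}
\Phi(t,h,f)=\LL f+hg+\Psi(t,h,f),\qquad\Psi(t,0,0)=0.
\end{equation}
Here $\LL$ is the \emph{transfer operator}
$$\LL f(\xi)=\frac1N\sum_{n=1}^N\E_{p_c}\Big[\one_{|B_{n+L}(\xi)|\leq Q}\sum_{x\in S_n(\xi)}f(\eta_x)\Big].$$
The vector $g$ is given by the same formula with $|B_{n+L-1}(\xi)|$ in place of the inner sum, so that $1/2\leq g\leq Q$ by~\eqref{cap}. Cauchy's estimates, which do not depend on the dimension, show that for $\varrho\leq1/(2Q)$,
\begin{equation}\label{lipschitz}
\Psi\text{ is }CQ^2\varrho\text{-Lipschitz on }\{|t|,|h|,\|f\|\leq\varrho\}.
\end{equation}

The magnetization itself provides an approximate eigenfunction. Put
$$h_*=e^{-\sqrt L},\qquad H=F_{p_c,h_*}/\sqrt{h_*}\in\C^\Sigma.$$
Proposition~\ref{fixed}, \eqref{apriori} and~\eqref{lipschitz} give $\|H-\LL H\|\leq L^C\sqrt{h_*}+e^{-cL}/\sqrt{h_*}$. Thus
\begin{equation}\label{H}
0\leq H\leq CD,\qquad H(o)\geq c,\qquad\|H-\LL H\|\text{ is negligible.}
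\end{equation}

\subsection{A minorization}
Until the end of this section, $p=p_c$, so all clusters are finite. We are going to bound $\LL$ from below by an operator of rank one.

Let $\Lambda$ be the smallest ball of $G$ centered at $o$ with at least $D^{16}$ vertices, and let $r$ be its radius. Then $|\Lambda|\leq CD^{16}$. Since a non-amenable graph has exponential growth, $r\leq C\log L$. For $x\in W\subset V$, let $R(x,W)$ be the set of endpoints of the self-avoiding paths of $G$ that start at $x$, have length between $0$ and $r$, and meet $W$ only at $x$. Consider the event
$$\mathcal E=\big\{|K|\leq D^4,\ w(R(o,K))\geq D^8w(K)\big\}.$$
It says that the cluster is small and that its root is easy to reach from outside. Let $\zeta=(B_{L-1}(o),S_L(o))$, and define a measure $\nu_0$ on $\Sigma$ by
$$\nu_0(f)=\E[\one_{\mathcal E}f(\zeta)].$$

\begin{lemma}\label{nondeg}
We have $\nu_0(H)\geq L^{-C}$.
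\end{lemma}

\begin{proof}
Here $z=1-h_*$, and balls are centered at $o$ unless stated otherwise. For $x\in V$, let
$$\mathcal E_x=\big\{|B_L(x)|\leq D,\ w(R(x,B_L(x)))\geq D^{12}w(B_L(x))\big\}.$$
Also let
$$\mathcal O=\big\{|B_{2L}|\leq D,\ K\cap\Lambda\subset B_L,\ w(B_{2L})\leq D^3\big\}.$$
By Lemmas~\ref{balls} and~\ref{long}, the first two conditions in $\mathcal O$ fail with probability at most $e^{-cL}$. By~\eqref{transport}, $\E\,w(B_{2L})=\E|B_{2L}|\leq CL$, so the third fails with probability at most $CL/D^3$. On the event $|B_{2L}|\leq D$, the Markov property and~\eqref{apriori} give $\E[1-z^{|K|}\mid\FF_{2L}]\leq CD\sqrt{h_*}$. Therefore
\begin{equation}\label{nice}
\E\big[\one_{\mathcal O}(1-z^{|K|})\big]\geq M(p_c,h_*)-e^{-cL}-CLD^{-2}\sqrt{h_*}\geq c\sqrt{h_*}.
\end{equation}

Assume that $\mathcal O$ holds. Every $y\in\Lambda$ belongs to $R(x,K)$, where $x$ is the last vertex of $K$ on a geodesic of $G$ from $o$ to $y$. Such an $x$ lies in $K\cap\Lambda\subset B_L$, so it takes at most $D$ values. Moreover $w(\Lambda)=|\Lambda|\geq D^{16}$, by~\eqref{transport}. Hence some $x\in K\cap\Lambda$ satisfies $w(R(x,K))\geq D^{15}$. Since $B_L(x)\subset B_{2L}$ and $R(x,K)\subset R(x,B_L(x))$, the event $\mathcal E_x$ holds, and $K_x=K$. Summing over $x\in\Lambda$ and using transitivity, we deduce from~\eqref{nice} that
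$$|\Lambda|\,\E\big[\one_{\mathcal E_o}(1-z^{|K|})\big]\geq c\sqrt{h_*}.$$
The event $\mathcal E_o$ belongs to $\FF_L$, and on it $\E[1-z^{|K|}\mid\FF_L]\leq Dh_*+\sqrt{h_*}H(\zeta)$. Thus
\begin{equation}\label{exposed}
\E[\one_{\mathcal E_o}H(\zeta)]\geq L^{-C}.
\end{equation}

It remains to pass from $\mathcal E_o$ to $\mathcal E$. Condition on $\FF_L$, assume $\mathcal E_o$, and dominate $K\setminus B_{L-1}$ by the clusters $K'_x$, $x\in S_L$, of an independent percolation. With probability at least $1-CD^{-1/2}$, they all have at most $D^3$ vertices. By~\eqref{transport}, $\E[w(K'_x)\one_{|K'_x|\leq D^3}]\leq D^3w(x)$. So with conditional probability at least $1/2$, we have both $|K|\leq D^4$ and $w(K)\leq D^4w(B_L)$. If in addition $K\cap\Lambda\subset B_L$, then $R(o,K)=R(o,B_L)$ and $\mathcal E$ holds. Consequently,
$$\nu_0(H)\geq\tfrac12\E[\one_{\mathcal E_o}H(\zeta)]-\|H\|\,\PP(K\cap\Lambda\not\subset B_L),$$
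and~\eqref{exposed} concludes the proof.
\end{proof}

For $\xi=(A,S)\in\Sigma$, let $\sigma(\xi)$ be the probability that $|K_\xi|\leq D^7$ and that $K_\xi$ contains a vertex whose distance from $A$ in $G$ exceeds $r$. The second condition is void if $A$ is empty.

\begin{lemma}\label{survival}
We have $\LL1\leq2Q\sigma+e^{-cL}$.
\end{lemma}

\begin{proof}
A family contributes to $\LL1(\xi)$ only if it reaches level $n+L$. Hence $\LL1(\xi)\leq Q\,\PP(S_L(\xi)\neq\emptyset)$. The probability that $S_L(\xi)$ comes within distance $r$ of $A$ is at most $|S||A||\Lambda|\|T^{(L)}\|\leq e^{-cL}$. The probability that $|B_L(\xi)|>D^2$ is also at most $e^{-cL}$. Given $\FF_L$, on the event $|B_L(\xi)|\leq D^2$, the Markov property shows that $|K_\xi|>D^7$ with probability at most $D^2\,\PP(|K|>D^5)\leq1/2$. Thus $\sigma(\xi)\geq\frac12\PP(S_L(\xi)\neq\emptyset)-e^{-cL}$.
\end{proof}

We now glue two clusters. Joining clusters whose roots have been moved apart is a classical device \cite{AN}. What matters here is that the joining path has length $O(\log L)$, so that its cost is polynomial.

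\begin{lemma}\label{glue}
For every non-negative $f\in\C^\Sigma$, we have $\LL f\geq L^{-C}\nu_0(f)\,\sigma$.
\end{lemma}

\begin{proof}
Fix $\xi=(A,S)\in\Sigma$. Let $X_1$ be a value of $\mathbf K_\xi$ in the event defining $\sigma(\xi)$, and choose a vertex $v$ of $X_1$ at distance more than $r$ from $A$. Let $X_2$ be a connected subgraph of $G$ and let $x$ be one of its vertices. Call $(x,X_2)$ \emph{compatible} with $X_1$ if
\begin{itemize}
\item $X_2$ has at most $D^4$ vertices, none of which lies in $A$ or in $X_1$,
\item and $v\in R(x,X_2)$.
\end{itemize}
In that case, choose a path witnessing the second condition and stop it at its first visit to $X_1$. The resulting path $\pi$ has length between $1$ and $r$. It avoids $A$, because it stays within distance $r$ of $v$.

The graph $X=X_1\cup\pi\cup X_2$ is a possible value of $\mathbf K_\xi$. An edge which has to be closed for $\mathbf K_\xi=X$ has to be closed for $\mathbf K_\xi=X_1$, or has to be closed for $\mathbf K_x=X_2$, or touches an interior vertex of $\pi$. Hence
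\begin{equation}\label{weight}
\PP(\mathbf K_\xi=X)\geq\big(p_c(1-p_c)^d\big)^r\,\PP(\mathbf K_\xi=X_1)\,\PP(\mathbf K_x=X_2).
\end{equation}

The graph $X$ has at most $Q$ vertices, and the level of $x$ in $X$ lies between $1$ and $D^7+r\leq N$. Every path of $X$ from $S$ to $X_2$ runs through $\pi$. So $x$ and its descendants are exactly the vertices of $X_2$. It follows that $\eta_x$ is the state $\zeta(x,X_2)$ formed by the ball of radius $L-1$ and the sphere of radius $L$ about $x$ in $X_2$. Moreover, $\pi$ is the last part of the ancestral line of $x$. The pair $(X,x)$ and the length of $\pi$ thus determine $X_1$ and $X_2$, so that the map $(X_1,x,X_2)\mapsto(X,x)$ is at most $r$-to-one. Since $r\leq C\log L$, the definition of $\LL$ and~\eqref{weight} yield
$$\LL f(\xi)\geq L^{-C}\sum_{X_1}\PP(\mathbf K_\xi=X_1)\sum_{(x,X_2)\text{ compatible}}\PP(\mathbf K_x=X_2)\,f(\zeta(x,X_2)).$$

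By~\eqref{haar} and the invariance of $f$, the inner sum equals
$$\E\Big[f(\zeta)\,\lambda\big\{\gamma:(\gamma o,\gamma\mathbf K_o)\text{ is compatible with }X_1\big\}\Big].$$
Again by~\eqref{haar}, the set of $\gamma$ such that $v\in\gamma R(o,K)$ has measure $w(R(o,K))$. The set of $\gamma$ such that $\gamma K$ meets $A$ or $X_1$ has measure at most $(D+D^7)w(K)$. On the event $\mathcal E$, the difference is at least $w(K)\geq1$. The inner sum is therefore at least $\nu_0(f)$, and summing over $X_1$ concludes the proof.
\end{proof}

\subsection{Isolating the leading eigenvalue}
We subtract the rank one operator, as in Nummelin's splitting of a Markov chain \cite{Num}.

\begin{proposition}\label{split}
There are a probability measure $\nu$ on $\Sigma$, a vector $s\geq0$ and a matrix $\NN$ with non-negative entries such that
$$\LL f=\NN f+\nu(f)s,\qquad\nu(H)\geq L^{-C},\qquad\Big\|\sum_{j\geq0}\NN^j\Big\|\leq L^C.$$
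\end{proposition}

\begin{proof}
Lemma~\ref{nondeg} and~\eqref{H} give $L^{-C}\leq\nu_0(1)\leq1$. Let $\nu=\nu_0/\nu_0(1)$ and $s=L^{-C}\nu_0(1)\sigma$, with the constant of Lemma~\ref{glue}. This defines $\NN\geq0$, and only the last bound needs a proof.

By Lemma~\ref{survival}, $\NN1\leq\LL1\leq L^Cs+e^{-cL}$. By~\eqref{H}, $\nu(H)s$ differs from $H-\NN H$ by a negligible amount. Hence, for some number $0<\tau\leq L^C$,
$$\NN1\leq\tau(H-\NN H)+\tfrac12.$$
The positive vector $u=2+2\tau H$ thus satisfies $1\leq u-\NN u$. Applying $\NN^j$ and summing over $j$, we get $\sum_j\NN^j1\leq u\leq L^C$.
\end{proof}

The following consequence is what we need in order to use $M$ as a coordinate.

\begin{corollary}\label{inverse}
The endomorphism $\mathcal B(f,h)=(f-\LL f-hg,\,f(o))$ of $\C^\Sigma\times\C$ is invertible, and $\|\mathcal B^{-1}\|\leq L^C$ for the supremum norm.
\end{corollary}

\begin{proof}
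Let $\mathcal R=\sum_j\NN^j$ and $\psi=\mathcal Rs$. If $\mathcal B(f,h)=(e,m)$, then
\begin{equation}\label{resolvent}
f=\nu(f)\psi+h\mathcal Rg+\mathcal Re.
\end{equation}
We first apply this to $(H,0)$ and find that $\|\psi-H/\nu(H)\|$ is negligible. In view of~\eqref{H}, it follows that $\nu(\psi)-1$ is negligible, that $\psi(o)\geq L^{-C}$ and that $\|\psi\|\leq L^C$.

Now take any $(f,h)$. We have $\nu(\mathcal Rg)\geq\nu(g)\geq1/2$. Integrating~\eqref{resolvent} against $\nu$, and then evaluating it at $o$, we obtain
$$|h|\leq2|1-\nu(\psi)||\nu(f)|+L^C\|e\|,\qquad|\nu(f)|\leq L^C(|m|+|h|+\|e\|).$$
Since $1-\nu(\psi)$ is negligible, these combine into $|h|+|\nu(f)|\leq L^C(|m|+\|e\|)$. By~\eqref{resolvent}, $\|f\|$ satisfies a bound of the same form. Thus $\mathcal B$ is injective, hence invertible, with the stated estimate.
\end{proof}

\section{The equation of state}\label{Sstate}

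This section is built around the following result.

\begin{theorem}\label{state}
There are real numbers $a_{ij}$, $i\geq0$, $j\geq1$, such that for every $k$, as $\varepsilon$ tends to $0$ along admissible pairs $(p,h)$,
\begin{equation}\label{eqstate}
h=\sum_{i+j\leq k}a_{ij}\,t^iM(p,h)^j+O(\varepsilon^{k+1}).
\end{equation}
For every state $\xi=(A,S)$ with $A\cup S$ connected, $F_{p,h}(\xi)$ has an expansion of the same form, with coefficients $a_{ij}(\xi)$.
\end{theorem}

\subsection{Holomorphic approximations}

\begin{proposition}\label{holo}
There is $\alpha>0$ such that for all large $L$, there exists a holomorphic map $(f_L,h_L)$ from the bidisc $\{|t|,|m|<L^{-\alpha}\}$ to the unit ball of $\C^\Sigma\times\C$ with the following properties. It is real at real points and vanishes for $m=0$. For admissible pairs with $\varepsilon\leq L^{-2\alpha}$, writing $M=M(p,h)$, we have
$$|h-h_L(t,M)|+\|F_{p,h}-f_L(t,M)\|\leq e^{-cL}.$$
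\end{proposition}

\begin{proof}
Consider the map
$$\Theta_{t,m}(f,h)=\mathcal B^{-1}\big(\Psi(t,h,f),m\big).$$
By~\eqref{lipschitz} and Corollary~\ref{inverse}, we can take for $\varrho$ a fixed negative power of $L$ such that $\Theta_{t,m}$ is $\frac12$-Lipschitz on the closed ball of radius $\varrho$ whenever $|t|\leq\varrho$. We have $\Theta_{t,m}(0)=\mathcal B^{-1}(0,m)$. So if $\alpha$ is large and $|t|,|m|<L^{-\alpha}$, the map $\Theta_{t,m}$ preserves this ball. Let $(f_L,h_L)(t,m)$ be its fixed point. It is the uniform limit of the iterates of $0$. Hence it is holomorphic, real at real points, and zero for $m=0$.

If $\alpha$ is large and $\varepsilon\leq L^{-2\alpha}$, then~\eqref{apriori} shows that $(t,M)$ lies in the bidisc and that $(F_{p,h},h)$ lies in the ball. By Proposition~\ref{fixed}, \eqref{taylor} and Corollary~\ref{inverse}, $\Theta_{t,M}$ moves the point $(F_{p,h},h)$ by at most $e^{-cL}$. This point is therefore within $2e^{-cL}$ of the fixed point.
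\end{proof}

\subsection{Removing the truncation: proof of Theorem~\ref{state}}
Let $\varrho_L=L^{-5\alpha}$, and take $t\in[-\varrho_L,0]$ and $m\in[0,\varrho_L]$. Since $p\leq p_c$, the function $h\mapsto M(p,h)$ vanishes at $0$. It is continuous and at least $h$ on $[0,1]$, so it takes the value $m$ at some $h\in[0,m]$. For this pair, $\varepsilon\leq2\varrho_L^{1/2}\leq(L+1)^{-2\alpha}$. Proposition~\ref{holo}, applied with $L$ and with $L+1$, gives
$$|h_L-h_{L+1}|\leq2e^{-cL}\qquad\text{on }[-\varrho_L,0]\times[0,\varrho_L].$$

Recall the following case of the two-constants theorem. There is a universal $\beta>0$ such that a holomorphic function on a disc, bounded by $2$ everywhere and by $\eta\leq1$ on a radius, is bounded by $2\eta^\beta$ on the concentric disc of half the radius. Applying it in each variable in turn, we get $|h_L-h_{L+1}|\leq e^{-cL}$ on the complex bidisc of radius $\varrho_L/2$.

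Let $a^{(L)}_{ij}$ be the Taylor coefficients of $h_L$ at the origin. They are real and vanish for $j=0$. Cauchy's estimates give
$$|a^{(L)}_{ij}-a^{(L+1)}_{ij}|\leq(2L^{5\alpha})^{i+j}e^{-cL}.$$
Thus, for fixed $i$ and $j$, the sequence $a^{(L)}_{ij}$ converges exponentially fast to some $a_{ij}$.

Given an admissible pair with $\varepsilon>0$ small, choose $L=\lceil(\log\varepsilon)^2\rceil$. Then $\varepsilon\leq L^{-2\alpha}$, and $e^{-cL}$ is smaller than every power of $\varepsilon$. By Proposition~\ref{holo}, Taylor's formula and the bound $|M|\leq C\varepsilon$,
$$h=\sum_{i+j\leq k+1}a^{(L)}_{ij}t^iM^j+O\big((L^\alpha\varepsilon)^{k+2}\big)+O(e^{-cL}).$$
Both error terms are $O(\varepsilon^{k+1})$. So are the terms of degree $k+1$, and so is the error made by replacing $a^{(L)}_{ij}$ with $a_{ij}$. This proves~\eqref{eqstate}.

Finally, let $\xi=(A,S)$ with $A\cup S$ connected. If $S$ is empty, then $F_{p,h}(\xi)=0$. Otherwise, the orbit of $\xi$ is represented in $\Sigma$ for large $L$, and the same argument applies to the functions $f_L(t,m)(\xi)$. \qed

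\subsection{Smoothness at the threshold}
We need an elementary lemma.

\begin{lemma}\label{calculus}
Let $u$ be $C^\infty$ on an interval $(0,\delta)$. Assume that $u$ has an asymptotic expansion to all orders in non-negative integer powers of $t$ as $t\downarrow0$, and that each derivative of $u$ is bounded near $0$ by some power of $1/t$. Then $u$ extends to a $C^\infty$ function on $[0,\delta)$.
\end{lemma}

\begin{proof}
If $u''(t)=O(t^{-\ell})$, then $u'(t)=t^{-k}(u(t+t^k)-u(t))+O(t^{k-\ell})$ for every $k\geq1$. Inserting the expansion of $u$ to order $2k$, we see that $u'$ has the formally differentiated expansion. By induction, every derivative of $u$ has a finite limit at $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
Let $k\geq4$ and $P(t,m)=\sum_{i+j\leq2k}a_{ij}t^im^j$. For small $t\neq0$, take $h=|t|^k$ and set $\Delta=M(p,h)-\theta(p)$. Theorem~\ref{rough} gives $1/2\leq\chi(p)\leq C/|t|$ and $\E_p[|K|^2\one_{|K|<\infty}]\leq C|t|^{-3}$, so that
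$$\Delta=h\chi(p)+O(h^2|t|^{-3}).$$
Subtracting~\eqref{eqstate} at $(p,0)$ from~\eqref{eqstate} at $(p,h)$, we get
$$h=\partial_mP(t,\theta(p))\,\Delta+O(\Delta^2)+O(|t|^{2k+1}).$$
Dividing by $\Delta$ yields
\begin{equation}\label{chi}
\frac1{\chi(p)}=\partial_mP(t,\theta(p))+O(|t|^{k-3}).
\end{equation}

The rough estimates now determine the leading terms. For $t<0$, \eqref{chi} with $k\geq5$ reads $1/\chi(p)=a_{01}+a_{11}t+O(t^2)$. Since $\chi(p)\asymp1/|t|$, we have $a_{01}=0$ and $a_{11}<0$. For $t=0$ and $h>0$, \eqref{eqstate} becomes $h=a_{02}M^2+O(h^{3/2})$, so $a_{02}>0$. Writing $a=-a_{11}$ and $b=a_{02}$, we have found that
\begin{equation}\label{normal}
P(t,m)=m\big(bm-at+O(t^2+m^2)\big),\qquad a,b>0.
\end{equation}

For $t>0$, we have $P(t,\theta(p))=O(t^{2k+1})$ and $\theta(p)\asymp t$. So the polynomial $P(t,m)/m$ is $O(t^{2k})$ at $m=\theta(p)$. By~\eqref{normal} and the implicit function theorem, $\theta(p)$ agrees up to $O(t^{2k})$ with an analytic function of $t$ which vanishes at $0$ and has derivative $a/b$ there. As $k$ is arbitrary, $\theta$ has an expansion to all orders. By~\eqref{chi}, so does $1/\chi$ on each side of $p_c$, and $1/\chi(p)\sim a|t|$ on both sides. Hence $|t|\chi(p)$ has an expansion to all orders on each side, with constant term $1/a$.

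Finally, $\PP_p(|K|=n)$ is a sum of terms $p^i(1-p)^j$ with $i+j\leq dn$. For $|t|<\delta$, its $\ell$th derivative is thus bounded by $C_\ell n^\ell\,\PP_p(|K|=n)$. By Theorem~\ref{rough}~(b), the series defining $1-\theta$ and $\chi$ can be differentiated termwise for $0<|t|<\delta$, and each derivative is bounded by a power of $1/|t|$. Lemma~\ref{calculus} gives smoothness up to $p_c$, after decreasing $\delta$, with
\begin{equation}\label{amplitudes}
\chi_0=1/a,\qquad\theta'(p_c+)=a/b.
\end{equation}
Smoothness of $\theta$ on $(p_c,1)$ is given by \cite{HH}. The identity $\chi_0\theta'(p_c+)=4\pi c_0^2$ follows from~\eqref{amplitudes} and the value of $c_0$ computed at the end of Section~\ref{SLLT}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{IIC}]
The ball in question is determined by $\FF_{n+1}$, for the exploration started at $o$. Let $\mathcal A$ be one of the finitely many atoms of this $\sigma$-algebra, and let $\xi$ be the value of $(B_n(o),S_{n+1}(o))$ on $\mathcal A$. Then
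$$\PP_p(\mathcal A\mid|K|=\infty)=\PP_p(\mathcal A)\,\frac{F_{p,0}(\xi)}{\theta(p)}.$$
By Theorem~\ref{state}, $F_{p,0}(\xi)=a_{01}(\xi)\theta(p)+O(t^2)$. Since $\theta(p)\asymp t$, the right-hand side converges to $\PP_{p_c}(\mathcal A)\,a_{01}(\xi)$.
\end{proof}

\section{From the equation of state to the local limit theorem}\label{SLLT}

In this section, $p=p_c$. Since~\eqref{eqstate} holds for complex $h$, it describes the characteristic function of $|K|$ at low frequencies.

\begin{corollary}\label{puiseux}
There are real numbers $b_j$, with $b_1=b^{-1/2}$, such that for every $k\geq2$, as $z$ tends to $1$ in the closed unit disc,
$$\E\big[z^{|K|}\big]=1-\sum_{1\leq j<k}b_j(1-z)^{j/2}+O(|1-z|^{k/2}).$$
\end{corollary}

\begin{proof}
By~\eqref{normal}, we can write $\sum_{j\leq k}a_{0j}m^j=\phi(m)^2$, where $\phi$ is holomorphic near $0$, has real coefficients, and satisfies $\phi(0)=0$ and $\phi'(0)=\sqrt b$. Then~\eqref{eqstate} gives
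$$\phi(M)=\pm\sqrt h\,\big(1+O(|h|^{(k-1)/2})\big),$$
with the principal branch of the square root. By continuity, the sign is constant on a small punctured neighborhood of $1$ in the closed disc. It is $+$, because $M>0$ for $h>0$. We conclude by applying $\phi^{-1}$.
\end{proof}

For the other frequencies, we extract independent Bernoulli summands from $|K|$, a standard device for local limit theorems. They are provided by the leaves of the cluster.

\begin{lemma}\label{leaves}
On an extension of the probability space, there are a $\sigma$-algebra $\mathcal G$, a $\mathcal G$-measurable integer $Y$ and a constant $c_*>0$ such that for $|\vartheta|\leq\pi$ and large $n$,
$$\big|\E[e^{i\vartheta|K|}\mid\mathcal G]\big|\leq e^{-cY\vartheta^2},\qquad\PP(|K|\geq n/2,\ Y<c_*n)\leq e^{-cn}.$$
\end{lemma}

\begin{proof}
Give the vertices independent uniform labels. Let $I$ be the set of vertices other than $o$ whose label is smaller than those of all their neighbors. No two vertices of $I$ are adjacent. Call a vertex \emph{loose} if it lies in $I$ and at most one of its edges is open. Let $\mathcal G$ be generated by $I$, the set of loose vertices, and the status of the edges touching no loose vertex. Let $K^0$ be the cluster of $o$ after deletion of the loose vertices, and let $Y$ be the number of loose vertices adjacent to $K^0$ in $G$.

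A loose vertex is never interior to an open self-avoiding path. So $K$ consists of $K^0$ and of the loose vertices attached to $K^0$ by an open edge. Given $\mathcal G$, the configurations around distinct loose vertices are independent, each being conditioned to have at most one open edge. Thus $|K|-|K^0|$ is a sum of $Y$ independent Bernoulli variables with parameters in $[c,1-c]$. This gives the first inequality.

For the second, condition on $K$. By non-amenability, at least $c|K|$ vertices outside $K$ are adjacent to $K$, and a fixed proportion of them can be chosen at mutual distance at least $3$. Independently, with probability at least $(1-p_c)^d/(d+1)$, each chosen vertex lies in $I$ and has no open edge. Such a vertex is loose. Its neighbors in $K$ are not in $I$, so they lie in $K^0$, and the vertex is counted by $Y$. Chernoff's bound concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{LLT}]
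Fix a smooth function $\varphi$ with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\varphi_n(\vartheta)=\varphi(n^{1/4}\vartheta)$. Fourier inversion gives
\begin{equation}\label{fourier}
\PP(|K|=n)=\frac1{2\pi}\int_{-\pi}^\pi\E[e^{i\vartheta|K|}]\,e^{-in\vartheta}\varphi_n(\vartheta)\,d\vartheta+\E\big[\kappa_n(|K|-n)\big],
\end{equation}
where $\kappa_n(j)=\frac1{2\pi}\int_{-\pi}^\pi(1-\varphi_n(\vartheta))e^{ij\vartheta}d\vartheta$. We have $|\kappa_n|\leq1$, and integration by parts gives $|\kappa_n(j)|\leq C_\ell(n^{1/4}/|j|)^\ell$ for every $\ell$ and $j\neq0$.

The last term of~\eqref{fourier} is smaller than every power of $1/n$. Indeed, conditioning on $\mathcal G$ shows that the event $Y\geq c_*n$ contributes at most $e^{-c\sqrt n}$. The event $\{Y<c_*n,\ |K|\geq n/2\}$ has probability at most $e^{-cn}$. On the remaining event, $|K|<n/2$, so that $\kappa_n(|K|-n)=O(n^{-3\ell/4})$ for every $\ell$.

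In the integral in~\eqref{fourier}, we insert the expansion of Corollary~\ref{puiseux}, at a cost $O(n^{-k/8})$. For $j\geq0$, the function $(1-e^{i\vartheta})^{j/2}(1-\varphi_n(\vartheta))$ is smooth on the circle, and its $\ell$th derivative is $O(n^{\ell/4})$. Its $n$th Fourier coefficient is therefore smaller than every power of $1/n$, so we may remove the cutoff $\varphi_n$ from each term. Writing $[z^n]$ for the coefficient of $z^n$, we get
$$\PP(|K|=n)=-\sum_{1\leq j<k}b_j\,[z^n](1-z)^{j/2}+O(n^{-k/8}).$$

For even $j$, the coefficient vanishes when $n$ is large. For odd $j$, it equals
$$\frac{\Gamma(n-j/2)}{\Gamma(-j/2)\,\Gamma(n+1)}.$$
By Stirling's formula, this is $n^{-1-j/2}/\Gamma(-j/2)$ times an asymptotic series in $1/n$ with constant term $1$. Since $k$ is arbitrary and $\Gamma(-1/2)=-2\sqrt\pi$, the theorem follows, with
$$c_0=\frac1{2\sqrt{\pi b}}.$$
In view of~\eqref{amplitudes}, $4\pi c_0^2=1/b=\chi_0\theta'(p_c+)$, which also completes the proof of Theorem~\ref{smooth}.
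\end{proof}

\end{document}
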